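\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CYB}{\operatorname{CYB}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\hgt}{\operatorname{ht}}

\newtheorem{Df}{Definition}
\newtheorem{theorem}[Df]{Theorem}
\newtheorem{proposition}[Df]{Proposition}
\newtheorem{lemma}[Df]{Lemma}
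\newtheorem{corollary}[Df]{Corollary}
\numberwithin{Df}{section}
\numberwithin{equation}{section}

\begin{document}
\title{Convergence of the Etingof-Kazhdan quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Etingof-Kazhdan quantization of a Lie bialgebra is governed by a twist, which is a formal power series in $h$. We prove that for every finite dimensional complex Lie bialgebra this series converges in all finite dimensional representations of the double. Its sum extends meromorphically to $\C$, and is regular and invertible unless $2\pi i/h$ is a rational combination of eigenvalues of the classical r-matrix. As a consequence, every connected affine algebraic group with a quasitriangular Poisson structure has a non-formal quantization, and the rational and trigonometric Drinfeld-Kohno theorems hold for generic numerical $h$ for any r-matrix. We also show that quantization is a biholomorphism from classical r-matrices near $0$ onto quantum R-matrices near $1$.

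The proof rests on the fact that every classical r-matrix degenerates to a standard r-matrix of a reductive group.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite dimensional complex vector space, and let $r\in\End V\otimes\End V$ be a classical r-matrix, that is,
$$
\CYB(r):=[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0 .
$$
Etingof and Kazhdan \cite{EK1,EK2} attach to $r$ a twist $J=1+hr/2+\cdots$ and a solution $R=1+hr+\cdots$ of the quantum Yang-Baxter equation. The Drinfeld-Kohno theorem, and its trigonometric version due to Etingof and Geer \cite{EG}, express through $R$ the monodromy of the Knizhnik-Zamolodchikov (KZ) equations attached to $r$. This monodromy is an entire function of $h$, but $J$ and $R$ are only formal series. So for a general $r$ these theorems do not apply to any value $h\ne0$, and the quantum groups occurring in them are defined only over $\C[[h]]$.

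The main result of this paper is that $J$ and $R$ converge for every $r$, and extend to meromorphic functions on the whole $h$-plane.

More precisely, call $h\neq0$ \emph{resonant} if $2\pi i/h$ is a rational linear combination of the eigenvalues of $r$ on $V\otimes V$. For the standard r-matrix of a simple Lie algebra this says that $e^h$ is a root of unity. We prove that at every other $h$ the twist is holomorphic and invertible, on all tensor constructions from $V$ at once. There are three main consequences.
\begin{enumerate}
\item Let $G$ be a connected affine algebraic group with a quasitriangular Poisson structure. For each non-resonant $h$ it has a quantization $\C_h[G]$, a finitely generated Hopf algebra over $\C$ whose comodules form the KZ braided category of $G$.
\item The formula of \cite{EG} for the monodromy of the trigonometric KZ equations holds for all numerical $h$ outside a discrete set.
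\item The map $r\mapsto R|_{h=1}$ is a biholomorphism from a neighborhood of $0$ in the variety of classical r-matrices onto a neighborhood of $1$ in the variety of quantum R-matrices. Moreover, the braid group representations given by any R-matrix close to $1$ have the same composition factors as the KZ monodromy for a reductive Lie algebra.
\end{enumerate}

To our knowledge, numerical values of $h$ have so far been accessible only for special r-matrices. For simple Lie algebras the braided category in (1) was described by Kazhdan and Lusztig \cite{KL}, and the Belavin-Drinfeld r-matrices were quantized by explicit formulas in \cite{ESS}. The twist $J$ was studied for generic $h$ in \cite{EK6} for the standard r-matrix of a Kac-Moody algebra, where a grading makes the problem finite dimensional. For unipotent groups the series terminates, and this was used in \cite{EGe}. The formal version of the first assertion of (3) is the dequantization theorem of \cite{EK2,EE}. Together with Artin's theorem \cite{A} it gives some analytic isomorphism of the two germs, but not a canonical one, nor one compatible with tensor products.

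The twist is a matrix element of a connection operator for the KZ equations on four modules. Two of them are dual Verma modules, on which the Casimir tensor acts by differential operators, so termwise estimates give only factorial bounds. With a single module of this kind the KZ system reduces to one of finite rank. This is how the trigonometric KZ equations arise in \cite{EG}. With two, the rank is infinite, but we show that the matrix element in question can still be computed in a system of finite rank. The reason is a structure theorem which we have not found in the literature: for a suitable grading of $V$, every classical r-matrix is a standard r-matrix of a reductive group plus terms of positive degree. Its proof uses the Belavin-Drinfeld classification for simple Lie algebras \cite{BD}, and an induction on Levi subalgebras of the kind used by Delorme \cite{De}. Unlike \cite{EG}, we treat only the purely even case; we do not know whether the results extend to all Lie superalgebras.

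Section 2 fixes notation. Section 3 describes the twist, states the main theorem and derives its consequences. The structure theorem is proved in Section 4, and standard r-matrices are studied in Section 5. Section 6 contains the reduction to finite rank and the proof of the main theorem.

\section{Preliminaries}\label{S:Pre}

The material of this section is standard; see \cite{ES}. The ground field is $\C$, and all Lie algebras are finite dimensional.

Let $(\g,\g_+,\g_-)$ be a Manin triple; equivalently, $\g$ is the double of the Lie bialgebra $\g_+$. If $x_i\in\g_+$ and $y_i\in\g_-$ are dual bases, then $r=\sum x_i\otimes y_i$ satisfies $\CYB(r)=0$, and $\Omega=r+r_{21}$ is the Casimir tensor of $\g$.

Conversely, let $r\in\fa\otimes\fa$ satisfy $\CYB(r)=0$ in a Lie algebra $\fa$. The spans $\g_+$ and $\g_-$ of the left and right components of $r$ are subalgebras of $\fa$. Their external direct sum is a Manin triple, and its natural map to $\fa$ is a homomorphism taking the canonical element to $r$. We denote both elements by $r$. If $r=-r_{21}$, then $r^{-1}$ is a nondegenerate 2-cocycle on $\g_+=\g_-\subset\fa$.

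We call $r$ \emph{quasitriangular} if $r+r_{21}$ is $\fa$-invariant. In that case any subalgebra $\fb\subset\fa$ containing $\g_-$ is a Lie bialgebra. Its double $\fb^*\oplus\fb$ maps to $\fa$ by the identity on $\fb$ and by $\xi\mapsto(1\otimes\xi)(r)$ on $\fb^*$, and again the canonical element goes to $r$.

Let $\Phi(a,b)=f_1^{-1}f_0$ be the KZ associator. Here $f_0\sim z^{a/2\pi i}$ and $f_1\sim(1-z)^{b/2\pi i}$ are the normalized solutions at $0$ and $1$ of
$$
\frac{df}{dz}=\frac1{2\pi i}\Big(\frac az+\frac b{z-1}\Big)f .
$$
It is a series in noncommuting variables. It equals $1$ if $a$ and $b$ commute, and $\Phi(a+c,b)=\Phi(a,b)$ if $c$ commutes with $a$ and $b$. The Frobenius construction of $f_0$ and $f_1$ gives the following fact.

\begin{lemma}\label{L:Phi}
If $a,b$ are matrices, then $\Phi(ha,hb)$ is the Taylor series of a meromorphic function of $h\in\C$. This function is holomorphic and invertible at $h$, unless two eigenvalues of $ha$, or two eigenvalues of $hb$, differ by a nonzero element of $2\pi i\Z$.
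\end{lemma}

The \emph{Drinfeld category} is the category of $\g$-modules, with scalars extended to $\C[[h]]$, with associativity $\Phi_{X,Y,Z}=\Phi(h\Omega_{XY},h\Omega_{YZ})$ and braiding $\sigma e^{h\Omega/2}$, where $\sigma$ is the flip \cite{Dr}. The braid group $B_n$ acts on the object $X^{\otimes n}$ by the monodromy of the rational KZ equations
\begin{equation}\label{E:KZ}
\frac{\partial f}{\partial z_k}=\frac h{2\pi i}\sum_{j\ne k}\frac{\Omega_{kj}}{z_k-z_j}\,f .
\end{equation}

\section{The twist and the main results}

\subsection{The Etingof-Kazhdan twist}

We use the construction of \cite[Part II]{EK1}, on which \cite{EK2} and \cite{EG} are based; see also \cite{Se}. Let $M_\pm$ be the $\g$-module induced from the trivial $\g_\pm$-module, and let $\mathbb G,\mathbb G_\pm$ be the formal groups of $\g,\g_\pm$. Then $A=M_+^*$ is the algebra of functions on $\mathbb G/\mathbb G_+=\mathbb G_-$. For a finite dimensional $\g$-module $V$, the space
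$$
F(V)=\Hom_\g(M_-,A\otimes V)=(A\otimes V)^{\g_-}
$$
consists of the functions $\psi_v(g)=gv$, where $v\in V$. We identify it with $V$.

The \emph{twist} $J_{V,W}\in\End(V\otimes W)[[h]]$ is the map $F(V)\otimes F(W)\to F(V\otimes W)$ induced by
\begin{equation}\label{E:comp}
(A\otimes V)\otimes(A\otimes W)\to(A\otimes A)\otimes(V\otimes W)\to A\otimes(V\otimes W).
\end{equation}
Here tensor products are completed. The first arrow is made of associators and the inverse braiding, and the second is the multiplication of $A$. By \cite{EK1}, $J$ is a tensor structure on the forgetful functor of the Drinfeld category. The quantum R-matrix is defined by $\sigma R_{V,W}=J_{W,V}^{-1}\,\sigma e^{h\Omega/2}J_{V,W}$.

Number the factors $A,V,A,W$ by $1,2,3,4$, and write $\Omega_{2,34}=\Omega_{23}+\Omega_{24}$, and so on. Apart from a flip, the first arrow in \eqref{E:comp} is
\begin{equation}\label{E:J}
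\begin{split}
\cJ={}&\Phi(-h\Omega_{13,24},h\Omega_{3,24})^{-1}\,\Phi(h\Omega_{23},h\Omega_{24})\,e^{-h\Omega_{23}/2}\\
&\times\Phi(h\Omega_{23},h\Omega_{34})^{-1}\,\Phi(h\Omega_{12},h\Omega_{2,34}).
\end{split}
\end{equation}
In the first factor we have replaced $\Omega_{13}$ by $-\Omega_{13,24}$. This is allowed because $\Omega_{13}+\Omega_{13,24}$ commutes with $\Omega_{13}$ and $\Omega_{3,24}$. Thus $\cJ$ is a series in the five operators $\Omega_{12},\Omega_{14},\Omega_{23},\Omega_{34},\Omega_{24}$.

Consider the space of regular functions
$$
\cF=\C[GL(V)\times GL(V)]\otimes\End(V\otimes V)
$$
of two variables $g,g'$. Let $\varphi(g,g')=g\otimes g'$, and let $\ev:\cF\to\End(V\otimes V)$ be evaluation at $(1,1)$. For $y\in\End V$, let $\partial_y$ and $\partial'_y$ be the left invariant vector fields in $g$ and $g'$. To any tensor $r=\sum x_i\otimes y_i\in(\End V)^{\otimes2}$ we attach the following operators on $\cF$, in which matrices act by left multiplication:
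\begin{equation}\label{E:ops}
\begin{aligned}
\Omega_{12}&=-\sum(gx_ig^{-1}\otimes1)\,\partial_{y_i},&
\Omega_{14}&=-\sum(1\otimes gx_ig^{-1})\,\partial_{y_i},\\
\Omega_{23}&=-\sum(g'x_ig'^{-1}\otimes1)\,\partial'_{y_i},&
\Omega_{34}&=-\sum(1\otimes g'x_ig'^{-1})\,\partial'_{y_i},\\
\Omega_{24}&=r+r_{21}.
\end{aligned}
\end{equation}

\begin{lemma}\label{L:ops}
Let $r$ be the image of the canonical element in $(\End V)^{\otimes2}$. Pullback to $\mathbb G_-\times\mathbb G_-$ intertwines the operators \eqref{E:ops} with the operators of the same name on $A\otimes V\otimes A\otimes V$. Hence $J_{V,V}=\ev(\cJ\varphi)$.
\end{lemma}

\begin{proof}
An element $x\in\g$ acts on $A$ by $(xf)(g)=\frac d{dt}f(e^{-tx}g)|_{t=0}$. So at a point $g\in\mathbb G_-$, the element $\mathrm{Ad}_g(x)$ acts as $0$ if $x\in\g_+$, and as $-\partial_x$ if $x\in\g_-$. Now write $\Omega=(\mathrm{Ad}_g\otimes\mathrm{Ad}_g)\sum(x_i\otimes y_i+y_i\otimes x_i)$.
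\end{proof}

In particular, the coefficients of $h^n$ in $J_{V,V}$ and $R_{V,V}$ are homogeneous polynomials of degree $n$ in the matrix $r$. They do not depend on the Manin triple which realizes $r$.

\subsection{The main results}

Fix a Manin triple and a finite dimensional $\g$-module $V$. Let $\Gamma\subset\C$ be the $\Q$-span of the eigenvalues of $r$ on $V\otimes V$. Thus $h$ is resonant if $h\ne0$ and $2\pi i/h\in\Gamma$. The resonant values form a countable set. Let $\mathcal C(V)$ be the category of subquotients of finite direct sums of tensor products of copies of $V$ and $V^*$.

\begin{theorem}\label{T:Main}
Let $X,Y,Z\in\mathcal C(V)$. The series $J_{X,Y}$, $R_{X,Y}$ and $\Phi_{X,Y,Z}$ converge near $h=0$ and extend to meromorphic functions on $\C$. These functions are holomorphic and invertible at every non-resonant $h$.
\end{theorem}

The proof occupies Sections 4--6. We first derive the consequences.

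Let $G\subset GL(V)$ be a connected closed subgroup, and let $r$ be a quasitriangular r-matrix for its Lie algebra. All finite dimensional rational $G$-modules lie in $\mathcal C(V)$. For non-resonant $h$, let $\mathcal D_h(G)$ be the category of these modules, with the KZ associator and braiding evaluated at $h$. The pentagon and hexagon identities hold by analytic continuation. For matrix coefficients $f(g)=\xi(gx)$ of $X$ and $f'(g)=\xi'(gy)$ of $Y$, set
\begin{equation}\label{E:star}
(f*f')(g)=(\xi\otimes\xi')\big(J_{X,Y}(h)^{-1}(g\otimes g)J_{X,Y}(h)(x\otimes y)\big).
\end{equation}
The Taylor series of this product at $h=0$ is the formal quantization of the Poisson group $G$ given by the twist $J$.

\begin{corollary}\label{C:Hopf}
For non-resonant $h$, the product \eqref{E:star} makes the coalgebra $\C[G]$ into a finitely generated coquasitriangular Hopf algebra $\C_h[G]$ of Gelfand-Kirillov dimension $\dim G$. Its category of finite dimensional comodules is equivalent to $\mathcal D_h(G)$ as a braided tensor category. In particular, the monodromy of \eqref{E:KZ} on $X^{\otimes n}$ is isomorphic to the representation $b_i\mapsto\sigma_{i,i+1}R(h)_{i,i+1}$ of $B_n$.
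\end{corollary}

\begin{proof}
By Theorem \ref{T:Main} and analytic continuation, $J(h)$ is a tensor structure on the forgetful functor of $\mathcal D_h(G)$. Tannakian reconstruction gives the coquasitriangular bialgebra $\C_h[G]$ and the equivalence. Let $W=\C\oplus V\oplus V^*$. Since $J(h)$ is invertible, the $*$-products of $n$ matrix coefficients of $W$ span the space of matrix coefficients of $W^{\otimes n}$. So $\C_h[G]$ is finitely generated and has the same growth as $\C[G]$.

To obtain the antipode, we check that $\mathcal D_h(G)$ is rigid. The usual maps $\C\to X\otimes X^*$ and $X^*\otimes X\to\C$ are morphisms in $\mathcal D_h(G)$. The two zigzag compositions formed from them are an endomorphism $z_X$ of $X$ and its transpose, and it suffices to show that $z_X$ is invertible. Since $z_X$ is natural in $X$, we may assume that $X$ is irreducible. Then $G$ acts through a reductive group, and $z_X$ is a scalar. The quantum dimension of $X$ in the Drinfeld category is $z_X^{-1}\dim X$. By Drinfeld's equivalence \cite{Dr} it equals the usual quantum dimension, which is a finite sum of exponentials in $h$. So $z_X$ has no zeros.
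\end{proof}

Next, let $s\in\End V$ satisfy $[s\otimes1+1\otimes s,r]=0$. The trigonometric KZ equations on $V^{\otimes n}$ are
\begin{equation}\label{E:tKZ}
\frac{\partial f}{\partial u_k}=\frac h{2\pi i}\Big(\sum_{j\ne k}\frac{r_{jk}e^{u_k-u_j}+r_{kj}}{e^{u_k-u_j}-1}+s^{(k)}\Big)f .
\end{equation}
Their monodromy is a representation of the braid group of $\C^*$, which has generators $b_1,\dots,b_{n-1},X_1$. By \cite[Theorem 3.2]{EG}, over $\C[[h]]$ it is isomorphic to the representation
\begin{equation}\label{E:EG}
b_i\mapsto\sigma_{i,i+1}R_{i,i+1},\qquad X_1\mapsto e^{h(s+\rho_r)^{(1)}}\,m_{01}(K_{01}\cdots K_{0n}).
\end{equation}
Here $\rho_r=\sum x_iy_i$, the map $m_{01}$ multiplies the factors $0$ and $1$, and $K$ is the image of $(1\otimes S)(R)$ in $(\End V)^{\otimes2}[[h]]$, where $S$ is the antipode.

\begin{corollary}\label{C:trig}
The operators \eqref{E:EG} are meromorphic functions of $h\in\C$. For $h$ outside a discrete subset of $\C$, they define a representation isomorphic to the monodromy of \eqref{E:tKZ}.
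\end{corollary}

\begin{proof}
The element $K$ is the inverse of $R$ in $\End V\otimes(\End V)^{op}$, so it is meromorphic. Thus both representations are defined over the field $\mathcal M$ of meromorphic functions on $\C$. Intertwiners are the solutions of a linear system over $\mathcal M$, and there is an invertible solution over $\C((h))$. Since $\mathcal M$ is infinite, there is one over $\mathcal M$. It is regular and invertible outside a discrete set.
\end{proof}

Let $Y_{cl}$ and $Y_q$ be the varieties of solutions in $\End(V\otimes V)$ of $\CYB(r)=0$ and of $R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}$, with their reduced structure. For $r\in Y_{cl}$, write $R_{V,V}=\sum h^nR_n(r)$.

\begin{corollary}\label{C:exp}
The series $Q(r)=\sum R_n(r)$ converges uniformly near $0$ in $Y_{cl}$. It defines a biholomorphism from a neighborhood of $0$ in $Y_{cl}$ onto a neighborhood of $1$ in $Y_q$, which commutes with conjugation by $GL(V)$.
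\end{corollary}

\begin{proof}
Let $P_n$ be a matrix entry of $R_n$, and let $Y$ be an irreducible component of the cone $Y_{cl}$. By Theorem \ref{T:Main}, $\sup_n|P_n(r)|^{1/n}<\infty$ for each $r\in Y$. Choose a finite surjective linear projection $p:Y\to\C^d$, of degree $m$. The coefficients $c_{n,k}$, $1\le k\le m$, of the characteristic polynomial of $P_n$ over $\C(z_1,\dots,z_d)$ are homogeneous polynomials of degree $kn$. At a generic point $z$, they are, up to sign, the elementary symmetric functions of the values of $P_n$ on $p^{-1}(z)$. By Baire's theorem, on some ball in $\C^d$ we have $|c_{n,k}|\le C^n$ for all $n,k$. A polynomial of degree $D$ which is bounded by $1$ on this ball is bounded by $c^D$ on the unit ball, with $c$ depending only on the ball. So the same estimate holds on the unit ball, with another $C$. Bounding the roots by the coefficients gives $|P_n(r)|\le(C'\|r\|)^n$ on $Y$.

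This proves uniform convergence. The sum is holomorphic on the reduced space $Y_{cl}$ by \cite[Chapter V]{GR}. It takes values in $Y_q$ and commutes with conjugation.

It remains to show that $Q$ induces an isomorphism of completed local rings. We follow \cite{EE}. The quantization of r-matrices is universal \cite{EK1,EK2}, in the following sense. There is a formal series $q(x)=1+x+\cdots$ on $\End(V\otimes V)$ which restricts to $Q$ on $Y_{cl}$, and such that the entries $c_j'$ of $q_{12}q_{13}q_{23}-q_{23}q_{13}q_{12}$ lie in the ideal $\mathfrak I\subset\C[[x]]$ generated by the entries $c_j$ of $\CYB(x)$. The $c_j$ are quadratic forms, and $c_j'-c_j$ has order at least three. So $c'_j-c_j\in\mathfrak m\mathfrak I$, where $\mathfrak m$ is the maximal ideal. By Nakayama's lemma, the $c_j'$ generate $\mathfrak I$. Hence the invertible formal map $q$ identifies the completions of the two schemes of solutions, and therefore also their reductions.
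\end{proof}

\begin{corollary}\label{C:braid}
Let $R\in Y_q$ be sufficiently close to $1$. There are a reductive subalgebra $\fl\subset\End V$ and an invariant tensor $\Omega_0\in S^2\fl$ with the following property. For every $n$, the representation $b_i\mapsto\sigma_{i,i+1}R_{i,i+1}$ of $B_n$ has the same composition factors as the monodromy of \eqref{E:KZ} with $h\Omega=\Omega_0$.
\end{corollary}

\begin{proof}
Write $R=Q(r)$ with $r$ small, and fix a braid. Its trace in the representation defined by $Q(hr)$ and its trace in the monodromy of \eqref{E:KZ} are holomorphic for $|h|\le1$. They have the same Taylor series, so they agree at $h=1$. By Theorem \ref{T:deg} below, $\Omega$ is a tensor $\Omega_0$ of the required kind and of degree zero, plus terms of positive degree. These terms do not affect traces. Finally, characters determine composition factors.
\end{proof}

\section{Degeneration of r-matrices}\label{S:deg}

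Let $L$ be a connected reductive group with Lie algebra $\fl$. Choose a maximal torus $T$, with Lie algebra $\ft$, and a system of positive roots. We call a quasitriangular r-matrix $r_0\in\fl\otimes\fl$ \emph{standard} if
$$
r_0=r_\ft+\sum_{\alpha>0}\Omega_\alpha ,
$$
where $r_\ft\in\ft\otimes\ft$, and $\Omega_\alpha$ is the component of $r_0+(r_0)_{21}$ in $\fl_\alpha\otimes\fl_{-\alpha}$. The symmetric part of $r_0$ may be degenerate, or zero. A cocharacter $\chi$ of $T$ defines a grading on every representation of $L$, and $r_0$ has degree zero.

\begin{theorem}\label{T:deg}
Let $r\in\End V\otimes\End V$ be a classical r-matrix. There are a connected reductive subgroup $L\subset GL(V)$, a standard r-matrix $r_0$ for $(L,T)$, and a cocharacter $\chi$ of $T$, such that $r_+=r-r_0$ is a sum of terms of positive degree.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{L:par}
Let $\fl$ be reductive and not abelian, and let $r\in\fl\otimes\fl$ be quasitriangular. Then one of the subalgebras $\g_+,\g_-\subset\fl$ lies in a proper parabolic subalgebra.
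\end{lemma}

\begin{proof}
Let $\fz$ be the center of $\fl$. A subalgebra of $\fl/\fz$ with a nonzero abelian ideal either normalizes a nontrivial unipotent subgroup or centralizes a nontrivial torus. In both cases it lies in a proper parabolic subalgebra \cite{BT}. So a subalgebra of $\fl$ which lies in no proper parabolic subalgebra is the direct sum of a nonzero semisimple algebra and a subspace of $\fz$.

Suppose that $\g_+$ and $\g_-$ both lie in no proper parabolic subalgebra. Then both are unimodular. In the Manin triple $\g_+\oplus\g_-$, the pairing of $\eta(r)=\sum[x_i,y_i]$ with $x\in\g_\pm$ is, up to sign, the trace of $\mathrm{ad}\,x$ on $\g_\pm$. Hence $\eta(r)=0$. The projection $r_\fs$ of $r$ to any simple factor $\fs$ of $\fl$ then satisfies $\eta(r_\fs)=0$.

If $r_\fs$ has nonzero symmetric part, the Belavin-Drinfeld classification \cite{BD} gives
$$
r_\fs=r'+\sum_{\alpha>0}e_\alpha\otimes e_{-\alpha}+\sum_{\alpha\ne\beta}c_{\alpha\beta}\,e_\alpha\wedge e_{-\beta}.
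$$
Here $r'$ lies in the tensor square of a Cartan subalgebra, $\alpha$ and $\beta$ are positive roots, and $(e_\alpha,e_{-\alpha})=1$ for an invariant form. The Cartan component of $\eta(r_\fs)$ is then dual to the sum of the positive roots, and is not zero. So every $r_\fs$ is skew-symmetric. By invariance, $\Omega\in\fz\otimes\fz$.

It follows that $r-\Omega/2$ is a skew-symmetric r-matrix. Its components span a subalgebra $\ff$ carrying a nondegenerate 2-cocycle $\omega$, and $\ff+\fz=\g_++\fz$. Thus $\ff=\ff'\oplus\fz'$, with $\ff'\ne0$ semisimple and $\fz'\subset\fz$. The cocycle identity gives $\omega(\ff',\fz')=0$. By Whitehead's lemma, on $\ff'$ we have $\omega(a,b)=\kappa(c,[a,b])$ for some $c\in\ff'$, where $\kappa$ is the Killing form. So the centralizer of $c$ in $\ff'$, which is nonzero, lies in the kernel of $\omega$. This is a contradiction.
\end{proof}

\begin{lemma}\label{L:red}
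Let $L$ be connected reductive, and let $r\in\fl\otimes\fl$ be quasitriangular. For a suitable choice of $T$, of positive roots and of $\chi$, the element $r$ is a standard r-matrix plus terms of positive degree.
\end{lemma}

\begin{proof}
We use induction on $\dim L$. If $L$ is a torus, there is nothing to prove. Otherwise, by Lemma \ref{L:par}, there is a noncentral cocharacter $\chi_1$ for which $\g_+$ or $\g_-$ lies in nonnegative degrees. Suppose that $\g_+$ does.

Let $r^{i,j}$ be the component of $r$ of bidegree $(i,j)$. Then $r^{i,j}=0$ for $i<0$. Since $r=\Omega-r_{21}$, we also have $r^{i,j}=\Omega^{i,j}$ for $j<0$. But $\Omega^{i,j}=0$ unless $i+j=0$. Therefore
$$
r=r^{0,0}+\sum_{i>0}\Omega^{i,-i}+(\text{terms of positive degree}).
$$
The degree zero part of $r$ is again an r-matrix. The component of tridegree $(0,0,0)$ of its Yang-Baxter equation says that $\CYB(r^{0,0})=0$. So $r^{0,0}$ is a quasitriangular r-matrix for the centralizer $L_0$ of $\chi_1$.

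Apply the induction hypothesis to $L_0$, obtaining $T$, positive roots of $L_0$, and a cocharacter $\chi_2$. Each $\Omega^{i,-i}$ is $L_0$-invariant. So we may take $\chi=m\chi_1+\chi_2$ with $m\gg0$, and declare positive the positive roots of $L_0$ and the roots which are positive on $\chi_1$.

If instead $\g_-$ lies in nonnegative degrees, the same argument gives the sum over $i<0$. We then use the roots which are negative on $\chi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:deg}]
The subalgebra $\fa=\g_++\g_-\subset\End V$ is the image of a Manin triple, so $r$ is quasitriangular for $\fa$. Split a composition series of the $\fa$-module $V$ by a cocharacter $\chi_0$, so that $\fa$ lies in nonnegative degrees and the graded pieces of $V$ are the composition factors. Taking the degree zero part is a homomorphism from $\fa$ onto a Lie algebra $\bar\fa$ which acts irreducibly on each piece. So $\bar\fa$ is reductive, and its center acts by a scalar on each piece.

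Let $L$ be generated by $\exp[\bar\fa,\bar\fa]$ and by the torus of operators which are scalar on each piece. The degree zero part of $r$ is a quasitriangular r-matrix for $L$, and $\chi_0$ is central in $L$. Apply Lemma \ref{L:red} to this r-matrix, and add a large multiple of $\chi_0$ to the resulting cocharacter.
\end{proof}

Let $P$ be the character lattice of $T$; it is generated by the weights of $V$. Fix a homomorphism $\hgt:P\to\Z$ which is positive on the positive roots, and call it the \emph{height}. If $W$ is a rational $GL(V)$-module, then on $W\otimes W$ the operator $r_+$ raises the degree. The operator $r_0-r_\ft$ preserves the degree and raises the height in the first factor. So the eigenvalues of $r$ on $W\otimes W$ are the numbers $r_\ft(\mu,\nu)$, where $\mu,\nu$ are weights of $W$. In particular,
\begin{equation}\label{E:Gamma}
\Gamma=\mathrm{span}_\Q\{r_\ft(\mu,\nu):\mu,\nu\in P\},
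\end{equation}
and the eigenvalues of $r$ on $X\otimes X$ lie in $\Gamma$ for all $X\in\mathcal C(V)$.

{\bf Remark.} If $r$ is nilpotent on $V\otimes V$, then $r_\ft=0$, and hence $r_0=0$. In this case $J_{V,V}$ is a polynomial in $h$.

\section{Standard r-matrices}\label{S:std}

In this section $r_0$ is a standard r-matrix for $L\subset GL(V)$, and $\Gamma$ is given by \eqref{E:Gamma}. We use category $\cO$, as in \cite{KL,EK6}.

Let $B=NT$ be the Borel subgroup corresponding to the \emph{negative} roots, with Lie algebra $\fb=\fn\oplus\ft$. It contains the right components of $r_0$. So $r_0$ is the image of the canonical element of the double $\fd=\fb^*\oplus\fb$, with $\g_+=\fb^*$ and $\g_-=\fb$. Since $T$ preserves $r_0$, the algebra $\fd$ is graded by $P$:
$$
\fd=\fn\oplus\fh\oplus\fn^*,\qquad\fh=\ft\oplus\ft^* .
$$
Here $\fh$ is abelian, and $\fn^*$ has positive weights. Put $\fp=\fh\oplus\fn^*$.

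For $\nu\in P$, let $\hat\nu\in\fh^*$ be equal to $\nu$ on $\ft$ and to $r_\ft(\nu,\cdot)$ on $\ft^*$. Then $\fh$ acts on the weight space $V[\nu]$ by $\hat\nu$. The map $\fd\to\fl$ is the identity on $\fn$, so the weights of $\fh$ on $\fn$ are $-\hat\alpha$, where $\alpha>0$. By duality, its weights on $\fn^*$ are $\hat\alpha$. We extend each $\nu\in P$ by zero on $\ft^*$, and let $\Lambda\subset\fh^*$ be the group generated by all $\nu$ and $\hat\nu$. The form on $\fh^*$ induced by that of $\fd$ satisfies $(\Lambda,\Lambda)\subset\Gamma$. The height of $\lambda\in\Lambda$ is that of $\lambda|_\ft$.

Let $\cO$ be the category of $\fd$-modules which are direct sums of $\fh$-weight spaces with weights in $\Lambda$, such that for each $k$ the weight spaces of height at most $k$ have finite total dimension. It contains $V$ and is closed under tensor products.

\begin{lemma}\label{L:spec}
For $X,Y\in\cO$, the eigenvalues of $\Omega$ on $X\otimes Y$ lie in $\Gamma$.
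\end{lemma}

\begin{proof}
Let $C$ be the Casimir element of $\fd$. A generalized eigenspace of $C$ on an object of $\cO$ is a submodule, so it contains a weight vector killed by $\fn$. If this vector has weight $\lambda$, then $C$ acts on it by $(\lambda,\lambda)-\sum_{\alpha>0}(\lambda,\hat\alpha)\in\Gamma$. Now $2\Omega=\Delta(C)-C\otimes1-1\otimes C$, and the three terms commute.
\end{proof}

For $\lambda\in\Lambda$, let $\nabla_\lambda\in\cO$ be the sum of the weight spaces of the module coinduced from the character $\C_\lambda$ of $\fp$. Thus $\Hom_\fd(X,\nabla_\lambda)=\Hom_\fp(X,\C_\lambda)$ for $X\in\cO$. Let $e_\lambda\in\nabla_\lambda$ be the lowest weight vector. There are unique morphisms $m:\nabla_\lambda\otimes\nabla_\mu\to\nabla_{\lambda+\mu}$ taking $e_\lambda\otimes e_\mu$ to $e_{\lambda+\mu}$.

For $\nu\in P$, the module $\nabla_\nu$ is the submodule of $A$ consisting of the functions $ut\mapsto f(u)\nu(t)^{-1}$, where $u\in N$, $t\in T$ and $f\in\C[N]$. On these modules $m$ is the product of functions. So
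\begin{equation}\label{E:CB}
\C[B]=\bigoplus_{\nu\in P}\nabla_\nu\subset A,
\end{equation}
and $\psi_v\in\nabla_{-\nu}\otimes V$ for $v\in V[\nu]$. Hence \eqref{E:comp} can be computed in finite dimensional weight spaces. By Lemmas \ref{L:Phi} and \ref{L:spec}, the twist $J_{V,V}$ of $r_0$ is meromorphic, and holomorphic at non-resonant $h$.

\begin{proposition}\label{P:inv}
The twist $J_{V,V}$ of $r_0$ is invertible at every non-resonant $h$.
\end{proposition}

\begin{proof}
We use a triangularity argument, similar to the one for fusion operators in \cite{EV}. Evaluate the associators and braidings at $h$. By analytic continuation, the direct sums of objects of $\cO$ then form a braided tensor category.

If $u_1,u_2,u_3$ are weight vectors killed by $\fn$, then each $\Omega_{ij}$ acts on $u_1\otimes u_2\otimes u_3$ by a scalar. So the associator fixes this vector. This has two consequences.
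\begin{itemize}
\item[(a)] The product $m$ makes $\nabla=\bigoplus_{\lambda\in\Lambda}\nabla_\lambda$ an associative algebra with unit $e_0$ in our category. Indeed, a morphism $\nabla_\lambda\otimes\nabla_\mu\otimes\nabla_\kappa\to\nabla_{\lambda+\mu+\kappa}$ is determined by its value on the lowest weight vector.
\item[(b)] If $Y$ is a left or right $\nabla$-module, then the vectors $e_\lambda$ define an action of the group $\Lambda$ on $Y^\fn$. In particular, they act invertibly.
\end{itemize}
The object $X=\nabla\otimes V$ is a left $\nabla$-module. It is also a right $\nabla$-module, by means of the inverse braiding of $V$ with $\nabla$. By coherence, the map \eqref{E:comp} on $\psi_v\otimes\psi_w$ is given by the invertible operator $\Phi_{\nabla,V,V}$ composed with
$$
J':X\otimes(\nabla\otimes V)\xrightarrow{\ \Phi^{-1}\ }(X\otimes\nabla)\otimes V\longrightarrow X\otimes V .
$$
So it suffices to show that $v\otimes w\mapsto J'(\psi_v\otimes\psi_w)$ is injective.

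Let $V^k$ be the sum of the weight spaces of $V$ of height at least $k$; it is a $\fp$-submodule. The module $\nabla_\lambda\otimes V$ is coinduced from $\C_\lambda\otimes V$. Let $X^k_\lambda$ be its submodule coinduced from $\C_\lambda\otimes V^k$. A submodule which is not contained in $X_\lambda^k$ has nonzero image in $\C_\lambda\otimes V/V^k$. Hence $X^k_\lambda$ is the largest submodule all of whose weights have height at least $\hgt\lambda+k$. It follows that $X^k=\bigoplus_\lambda X^k_\lambda$ is a right $\nabla$-submodule of $X$. We have
\begin{equation}\label{E:gr}
X^k/X^{k+1}=\bigoplus_{\lambda\in\Lambda}\ \bigoplus_{\hgt\nu=k}V[\nu]\otimes\nabla_{\lambda+\hat\nu}.
\end{equation}
Consider the right action of $\nabla_\mu$ on the summand indexed by $(\lambda,\nu)$. By the universal property of coinduced modules, it lands in the summand indexed by $(\lambda+\mu,\nu)$, and it equals $c\otimes m$ for some $c=c(\lambda,\mu,\nu)\in\End V[\nu]$. By (b), $c$ is invertible.

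Now take $v\in V[\nu]$ and $w\in V[\nu']$, and put $k=\hgt\nu$. The vector $\psi_v$ is killed by $\fn$ and has height $0$, so it lies in $X^k_{-\nu}$. Its image in \eqref{E:gr} is $v\otimes e_{\hat\nu-\nu}$. By naturality of $\Phi$,
$$
J'(\psi_v\otimes\psi_w)\equiv c(-\nu,-\nu',\nu)v\otimes(e_{\hat\nu-\nu}\cdot\psi_w)\pmod{X^{k+1}\otimes V},
$$
where the dot is the left action of $\nabla$ on $\nabla\otimes V$. By (b), the right side defines an injective map on $V[\nu]\otimes V[\nu']$. Its image lies in the summand of \eqref{E:gr} indexed by $(-\nu-\nu',\nu)$, tensored with $V$. These summands are different for different pairs $(\nu,\nu')$. Given a nonzero element of $V\otimes V$, take the smallest height $k$ which occurs in its first factor. Its image under $J'$ is then nonzero modulo $X^{k+1}\otimes V$.
\end{proof}

\section{Convergence of the twist}\label{S:conv}

Now let $r$ be an arbitrary classical r-matrix on $V$, and write $r=r_0+r_+$ as in Theorem \ref{T:deg}. The operators \eqref{E:ops} are linear in $r$. So each of them decomposes as $\Omega_a=\Omega_a^0+\Omega_a^+$, where $a\in\{12,14,23,34,24\}$. The following proposition replaces them by matrices.

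\begin{proposition}\label{P:fin}
There are a finite dimensional space $E$, a vector $\tilde\varphi\in E$, a linear map $\widetilde{\ev}:E\to\End(V\otimes V)$, and operators $\tilde\Omega_a\in\End E$, such that:
\begin{enumerate}
\item for all $n\ge0$ and all $a_1,\dots,a_n$,
$$
\ev(\Omega_{a_1}\cdots\Omega_{a_n}\varphi)=\widetilde{\ev}(\tilde\Omega_{a_1}\cdots\tilde\Omega_{a_n}\tilde\varphi);
$$
\item every eigenvalue of a linear combination $\sum c_a\tilde\Omega_a$ is an eigenvalue of $\sum c_a\Omega_a^0$ on $\C[B]\otimes V\otimes\C[B]\otimes V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cF_k\subset\cF$ be the span of the vectors obtained by applying to $\varphi$ a product of operators $\Omega_a^0$ and $\Omega_a^+$, exactly $k$ of which are of the second kind.

\emph{Step 1: only finitely many $k$ matter.} Let $\chi$ act on $\cF$ by simultaneous conjugation of $g$, $g'$ and the value in $\End(V\otimes V)$. This defines a grading, which is respected by $\ev$. The vector $\varphi$ and the operators $\Omega_a^0$ have degree zero, while $\Omega_a^+$ is a sum of operators of positive degree. So $\cF_k$ lies in degrees at least $k$. Choose $d$ larger than all the degrees of $\End(V\otimes V)$. Then $\ev(\cF_k)=0$ for $k\ge d$.

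\emph{Step 2: the construction of $E$.} Let $I$ be the ideal of $B\times B$ in $\C[GL(V)\times GL(V)]$. The vector fields occurring in $\Omega_a^0$ are tangent to $B\times B$, and $\Omega^+_a$ has order at most one. Therefore
$$
\Omega_a^0I^j\cF\subset I^j\cF,\qquad\Omega_a^+I^{j+1}\cF\subset I^j\cF,\qquad\ev(I\cF)=0 .
$$
Let $E_k$ be the image of $\cF_k$ in $\cF/I^{d-k}\cF$, and put $E=E_0\oplus\cdots\oplus E_{d-1}$. We get well defined maps $\Omega_a^0:E_k\to E_k$ and $\Omega^+_a:E_k\to E_{k+1}$, where $E_d=0$. Let $\tilde\Omega_a$ be their sum. Let $\tilde\varphi$ be the image of $\varphi$ in $E_0$, and let $\widetilde\ev$ be induced by $\ev$ on each summand. Property (1) follows by expanding the product and using Step 1.

\emph{Step 3: the spectrum.} The module $I^j/I^{j+1}$ is the space of sections of a vector bundle on $B\times B$ which is equivariant under right translations. Hence
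\begin{equation}\label{E:normal}
I^j/I^{j+1}=\C[B\times B]\otimes S_j,
\end{equation}
where $S_j$ is the finite dimensional space of sections invariant under right translations. Functions, and the vector fields $\partial_y,\partial'_y$ with $y\in\fb$, act only on the first factor. So $I^j\cF/I^{j+1}\cF$, with the operators $\Omega_a^0$, is a direct sum of copies of $\C[B]\otimes V\otimes\C[B]\otimes V$. The operator $\sum c_a\tilde\Omega_a$ is block triangular, with diagonal blocks $\sum c_a\Omega^0_a$ acting on $E_k$. This gives (2).

\emph{Step 4: $E$ is finite dimensional.} Let $T\times T\times T$ act on $\cF$ by
$$
((t,t_1,t_2)f)(g,g')=(t\otimes t)\,f(t^{-1}gt_1,\;t^{-1}g't_2).
$$
This action preserves $I^j\cF$. Conjugating one of the operators \eqref{E:ops} by $(t,t_1,t_2)$ gives the same operator for another tensor. Namely, $r$ is conjugated by $t_1$ in $\Omega_{12}$ and $\Omega_{14}$, by $t_2$ in $\Omega_{23}$ and $\Omega_{34}$, and by $t$ in $\Omega_{24}$. Since $r_0$ is $T$-invariant, each $\Omega_a^0$ has weight zero, and each $\Omega_a^+$ is a finite sum of operators of definite weight. Also, $\varphi$ is a finite sum of weight vectors. So each $\cF_k$ lies in a sum of finitely many weight spaces.

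It remains to see that the weight spaces of $\cF/I^j\cF$ are finite dimensional. By \eqref{E:normal}, it suffices to check this for
$$
\C[B\times B]=\C[N\times N]\otimes\C[T\times T].
$$
The weights for $t_1$ and $t_2$ single out one character of $T\times T$. The weight for $t$ then determines the weight in $\C[N\times N]$ under simultaneous conjugation by $T$. The weight spaces of this algebra are finite dimensional, because it is generated by finitely many weight vectors of positive height.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
All three series are natural in their arguments, so they are blocks of the corresponding series for $X\oplus Y\oplus Z$. By the end of Section \ref{S:deg}, passing from $V$ to this module does not enlarge $\Gamma$. So we may assume that $X=Y=Z=V$.

By Lemma \ref{L:ops} and Proposition \ref{P:fin}(1), we have
$$
J_{V,V}=\widetilde\ev(\tilde{\cJ}\tilde\varphi),
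$$
where $\tilde\cJ$ is the product \eqref{E:J} formed from the matrices $\tilde\Omega_a$. By Lemma \ref{L:Phi}, each factor of $\tilde\cJ$ converges near $h=0$ and is meromorphic on $\C$. Hence so is $J_{V,V}$.

Up to the factor $\pm h$, each argument of an associator in \eqref{E:J} is the Casimir tensor acting between two disjoint groups of the four factors. By Proposition \ref{P:fin}(2), formula \eqref{E:CB} and Lemma \ref{L:spec}, the eigenvalues of the corresponding matrix on $E$ lie in $\Gamma$. If $h$ is non-resonant, then $h\Gamma$ contains no nonzero element of $2\pi i\Z$. So $\tilde\cJ$ and $J_{V,V}$ are holomorphic at $h$.

By Step 1 above, $J_{V,V}$ is the twist of $r_0$, which has degree zero, plus terms of positive degree. So the two twists have the same determinant. By Proposition \ref{P:inv}, it does not vanish at non-resonant $h$. This proves the assertions about $J$, and those about $R$ follow from its definition.

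Finally, $\Omega$ has the same eigenvalues on $V\otimes V$ as its degree zero part $r_0+(r_0)_{21}$. These lie in $\Gamma$ by Lemma \ref{L:spec}. The assertions about $\Phi_{V,V,V}$ now follow from Lemma \ref{L:Phi}.
\end{proof}

\end{document}
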